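# The Power of Pan-Privacy over Local Privacy

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how much can be gained by moving from the local model of differential privacy (DP) to the *pan-private* model, in which a streaming algorithm sees raw data but must keep its memory private. Earlier work has compared the two models on individual problems, such as counting, uniformity testing, and anonymized histograms.

We compare them on all statistical problems at once. Every $\varepsilon$-pan-private algorithm that reads $n$ i.i.d. samples from a domain of size $D$ can be simulated by a sequentially interactive $\varepsilon$-local protocol with $O(\varepsilon^2n^4\log D)$ users. Hence pan-privacy is polynomially equivalent to the statistical query model. For testing, estimation, and risk minimization, $O(\min\{n^3,\varepsilon^2n^4\}\log D)$ users suffice. We prove that our simulation is optimal up to a factor of $O(\log n)$, even against fully interactive local protocols. In particular, for constant $\varepsilon$ the largest possible gap for a testing problem is cubic, whereas the familiar gaps are at most quadratic.

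## 1 Introduction

Differential privacy (DP) [DMNS06] is most often studied in two models. In the central model, a curator stores the raw data. In the local model, each user randomizes their own input before revealing anything. The pan-private model of Dwork et al. [DNPRY10] lies between them: the curator sees the inputs one at a time, and its memory at any single moment must be private.

This intermediate model can be much more accurate than the local model. For example, Ghazi, Kamath, Kumar, and Manurangsi [GKKM22] compute the anonymized histogram of $n$ items pan-privately with error $\widetilde O_\varepsilon(\sqrt n)$, while non-interactive local protocols incur error $\Omega_\varepsilon(n)$ [CGKM21]. They deduce pan-private estimators for entropy, support size, and support coverage. Uniformity testing over $[k]$ takes $\Theta(k^{2/3})$ samples pan-privately and $\Theta(k)$ locally [AJM20]. Selecting the best of $d$ attributes takes about $\sqrt d$ samples pan-privately (with approximate DP) and about $d$ locally [CU21].

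These results leave open what the model can do in general. For local DP the answer is classical: sequentially interactive protocols are polynomially equivalent to statistical query (SQ) algorithms [Kea98, KLNRS11]. Amin, Joseph, and Mao [AJM20] showed that pure pan-privacy against *two* intrusions coincides with this local model. To our knowledge, no characterization was known for the standard case of one intrusion. There was also evidence against one. Balcer and Cheu [BC20] found problems whose pan-private sample complexity is independent of the domain size while their local sample complexity is not. On this basis, Cheu and Ullman [CU21] noted that the SQ simulation does not extend to pan-privacy.

We show that a single factor of $\log D$, the bit length of one input, is the only obstruction. We also determine the polynomial overhead.

### 1.1 Our Results

Throughout, privacy holds for worst-case inputs, and accuracy is measured on i.i.d. samples from an unknown distribution $Q$ over $[D]$. Our results concern sample complexity and make no claim about running time. In the informal statements, $1/n\le\varepsilon\le1$.

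Our first result is that a local protocol can learn synthetic data that a given pan-private algorithm cannot tell from the real data.

**Theorem 1** (Informal; Theorem 8). *For every $\varepsilon$-pan-private algorithm $\mathcal M$ on $n$ samples, there is a sequentially interactive $\varepsilon$-local protocol with $O(\varepsilon^2n^4\log D)$ users that, for every $Q$, outputs a distribution $P$ such that $\mathcal M(P^n)$ and $\mathcal M(Q^n)$ are close in total variation.*

The theorem also covers $(\varepsilon,\delta)$-pan-privacy with $\delta\ll1/n$, in which case the local protocol is pure $2\varepsilon$-DP. It yields a characterization of the model.

**Corollary 2** (Informal; Corollary 19). *A statistical task on $d$-bit inputs can be solved pan-privately with $\mathrm{poly}(d)$ samples if and only if it can be solved with $\mathrm{poly}(d)$ statistical queries of tolerance $1/\mathrm{poly}(d)$.*

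For the usual tasks of statistics and learning, the same protocol needs fewer users.

**Theorem 3** (Informal; Theorem 9 and Corollary 17). *For hypothesis testing, estimation in a metric, risk minimization, and every task with at most $D^n$ different sets of correct answers, $n$ pan-private samples can be replaced by $O(\min\{n^3,\varepsilon^2n^4\}\log D)$ local users.*

The examples above suggest that the right overhead is quadratic. This turns out to be false.

**Theorem 4** (Informal; Theorems 12 and 20). *Whenever $n\gg1/\varepsilon$ and $\log D\gg\log^2n$, some task covered by Theorem 3 is solvable with $n$ pan-private samples but requires*
$$\Omega\left(\min\{n^3,\varepsilon^2n^4\}\cdot\frac{\log D}{\log n}\right)$$
*users in the fully interactive local model. For constant $\varepsilon$, there is also a binary testing problem with $\log D=O(\log^2n)$ that requires $\Omega(n^3/\log n)$ users.*

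Thus the dependence on each of $n$, $\varepsilon$, and $D$ in Theorem 3 is necessary, up to a factor of $\log n$.

### 1.2 Overview of Techniques

**A local randomizer inside every pan-private algorithm.** Users cannot simply pass the state of $\mathcal M$ to one another in public, since two consecutive states may reveal an input. However, given a public distribution $P$, a user can privately run $\mathcal M$ on $i-1$ samples from $P$ followed by their own input, and publish only the last state. This is a local randomizer. By the hybrid argument of Cheu and Ullman [CU21], if $\mathcal M$ distinguishes $P$ from $Q$, then for a random $i$ this randomizer distinguishes them with advantage $\Omega(1/n)$.

**Learning the reference distribution.** Cheu and Ullman fix $P$ in order to prove lower bounds. We instead put a prior on $Q$ and let $P$ be the current posterior mean. To measure progress, we imagine $n$ further samples from $Q$ that no user holds. Each hybrid step depends on $Q$ only through such samples and the test applied to the output. So, as long as the simulation fails, each user reveals $\Omega(1/n^2)$ nats about these objects. Their entropy is $O(n\log D)$, which gives the bound $O(n^3\log D)$. A minimax argument removes the prior.

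**The pan-private side of the separation.** Let $\varepsilon=1$ and $k\approx n^{3/2}$. We split a secret group element $c$ into two shares in $k$ independent ways, $c=a_hb_h$, and each sample is one labeled share. The algorithm groups the labels into $n$ buckets. A left share writes a noisy group element into its bucket, and a right share translates that element. Both operations keep the memory pointwise close to uniform. About $\sqrt n$ buckets receive a matching pair of shares, which is just enough to make $c$ stand out.

**The local side of the separation.** Each share has probability $1/(2k)$, so it barely affects any one user's messages. We show that the likelihood of a transcript, as a function of one pair $(a_h,b_h)$, is well approximated by a low-degree polynomial in functions of $a_h$ alone and of $b_h$ alone. In a quasirandom group, such a polynomial correlates with the event $a_hb_h=c$ for very few $c$.

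### 1.3 Other Related Work

Pan-private lower bounds for specific problems appear in [DNPRY10, MMNW11, AJM20, CU21]. Asi et al. [AFNNTZ26] recently used the fact that Gaussian aggregation can be simulated locally at the cost of a factor $n$ in the concentrated DP parameter. That simulation relies on the additive form of the mechanism.

The shuffle model is the other widely studied intermediate model. Its robust version is connected to pan-privacy by a reduction that pads the data [BCJM21, CU21]. Without robustness it can realize every central mechanism up to a statistical error [BEGI25], in sharp contrast with Corollary 2.

Several of our ingredients have precedents. Updating a reference distribution under an entropy budget underlies private multiplicative weights [HR10] and Feldman's characterization of SQ complexity [Fel17]. Using $k^{2/3}$ buckets to amplify collisions comes from [AJM20]. Products in non-abelian groups have been used for leakage resilience and communication lower bounds [MV13, GV15].

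## 2 Differential Privacy

Let $D\ge2$, and let $\Delta_D$ be the set of distributions over $[D]$. We write $\mathrm{TV}$ for total variation distance and measure information in nats. For a randomized map $R$ and a distribution $P$, $R(P)$ is the law of $R(z)$ for $z\sim P$. We take states, messages, and outputs to be discrete. In the general case, one replaces mass functions by densities.

**Definition 5** (Differential Privacy). A randomized algorithm $\mathcal M$ is *$(\varepsilon,\delta)$-DP* if $\Pr[\mathcal M(S)\in E]\le e^\varepsilon\Pr[\mathcal M(S')\in E]+\delta$ for every event $E$ and all input sequences $S,S'$ that differ in one position. We omit $\delta$ when it is zero.

**Pan-privacy.** An online algorithm starts in a random state $s_0$ and computes $s_i$ from $s_{i-1}$, the input $z_i$, and fresh randomness. The update rule may depend on $i$. The output is a randomized function of $s_n$.

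As in [GKKM22], the algorithm is *$(\varepsilon,\delta)$-pan-private* if each $s_i$ is an $(\varepsilon,\delta)$-DP function of the stream. We call it *strongly* pan-private if each pair ($s_i$, output) is DP, as required in [DNPRY10, AJM20]. Our simulations assume only the weaker notion, so they apply to both. Appendix B gives a cubic separation for the stronger one.

**Local DP.** There are $N$ users, each holding one input and private randomness. They communicate in public. The transcript includes any public coins, and the output is a randomized function of the transcript. The protocol is *$\varepsilon$-local* if the transcript is $\varepsilon$-DP. It is *sequential* if the users speak once each, in order. A *fully interactive* protocol has no such restriction.

**Fact 6.** *For every fully interactive $\varepsilon$-local protocol, the probability of a transcript $t$ on inputs $z_1,\dots,z_N$ can be written as $\rho(t)\prod_{u\in[N]}\ell_u(t,z_u)$, where $\rho(t)\ge0$ and $1\le\ell_u\le e^\varepsilon$.*

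Indeed, the product form holds for every communication protocol. Privacy bounds the ratio of any two values of $\ell_u(t,\cdot)$, and we rescale so that the smallest is 1.

We also use a standard conversion from approximate to pure randomizers (cf. [BNS18, FMT21]).

**Lemma 7** (Proof in Appendix A). *Let $R$ be an $(\varepsilon,\delta)$-DP map on a single input from $[D]$, and let $\mu$ be the law of $R(1)$. There is a map $R'$ such that, for all $z$ and $s$,*
$$\mathrm{TV}(R(z),R'(z))\le\delta\qquad\text{and}\qquad e^{-\varepsilon}\mu(s)\le\Pr[R'(z)=s]\le e^\varepsilon\mu(s).$$

In particular, $R'$ is $\varepsilon'$-DP, where from now on $\varepsilon':=\varepsilon$ if $\delta=0$ (as then $R'=R$) and $\varepsilon':=2\varepsilon$ otherwise.

**Statistical tasks.** A *task* consists of a family $\mathcal Q\subseteq\Delta_D$ and an *answer set* $A(Q)$ for each $Q\in\mathcal Q$. An algorithm *solves it with probability $p$* if, for every $Q\in\mathcal Q$, its output on i.i.d. samples from $Q$ lies in $A(Q)$ with probability at least $p$.

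## 3 Simulating Pan-Private Algorithms Locally

Fix an $(\varepsilon,\delta)$-pan-private algorithm $\mathcal M$ on $n$ inputs from $[D]$. For $P\in\Delta_D$ and $i\in[n]$, let $R_{P,i}(z)$ be the state of $\mathcal M$ after it reads $i-1$ independent samples from $P$ and then $z$. This is a mixture of $(\varepsilon,\delta)$-DP maps, so it is $(\varepsilon,\delta)$-DP. Let $R'_{P,i}$ be the map given by Lemma 7.

> **Algorithm 1** Local Learner of Synthetic Data.
>
> **Input:** User $u\in[N]$ holds $z_u$.
> **Parameter:** A finitely supported prior on $Q\in\Delta_D$.
>
> 1. For $u=1,\dots,N$:
>    - Compute the posterior mean $P_u:=\mathbb E[Q\mid T_{<u}]$.
>    - Draw $i_u\in[n]$ uniformly, using public coins.
>    - User $u$ publishes $T_u:=(i_u,\,R'_{P_u,i_u}(z_u))$.
> 2. Draw $U\in[N]$ uniformly and **return** $P:=P_U$.

Posteriors refer to the experiment in which $Q$ is drawn from the prior and the inputs are i.i.d. from $Q$. Whatever the actual inputs are, the protocol is sequential and $\varepsilon'$-local. The protocols in the next two theorems run Algorithm 1 with a prior chosen by public coins.

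**Theorem 8.** *Let $1/n\le\varepsilon\le1$ and $\beta\in(0,1)$. There is a sequential $\varepsilon'$-local protocol with $N=O(\varepsilon^2n^4\log D/\beta^4)$ users whose output $P$ satisfies, for every $Q\in\Delta_D$,*
$$\mathbb E_P\big[\mathrm{TV}(\mathcal M(P^n),\mathcal M(Q^n))\big]\le\beta+2n\delta.$$

**Theorem 9.** *Let $\varepsilon>0$ and $\beta\in(0,1)$, and let $\mathcal F$ be a finite family of $[0,1]$-valued functions on the outputs of $\mathcal M$. There is a sequential $\varepsilon'$-local protocol with*
$$N=\left\lceil n^2\big(n\ln D+\ln(2|\mathcal F|)\big)/\beta^2\right\rceil$$
*users whose output $P$ satisfies, for every $Q\in\Delta_D$ and $f\in\mathcal F$,*
$$\big|\mathbb E f(\mathcal M(P^n))-\mathbb E f(\mathcal M(Q^n))\big|\le\beta+2n\delta.$$
*The first expectation includes the randomness of $P$.*

Both theorems rest on the following property of Algorithm 1. Write $V:=(U,T_{<U})$, so that $P=\mathbb E[Q\mid V]$.

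**Lemma 10.** *Let $W$ be a finitely valued random variable that, given $Q$, is independent of the inputs and coins of Algorithm 1. Let $Q_W:=\mathbb E[Q\mid W,V]$. Then*
$$\sum_{i\in[n]}\mathbb E\big[\mathrm{TV}(R'_{P,i}(Q_W),R'_{P,i}(P))\big]\le n\sqrt{\frac{H(W)}{2N}}.$$

*Proof.* Fix $u$. Given $Q$, the input $z_u$ has law $Q$ and is independent of $(W,T_{<u})$. So its law given $T_{<u}$ is $P_u$, and its law given $(W,T_{<u})$ is $\mathbb E[Q\mid W,T_{<u}]$. Therefore
$$I(W;T_u\mid T_{<u})=\frac1n\sum_{i\in[n]}\mathbb E\Big[\mathrm{KL}\big(R'_{P_u,i}(\mathbb E[Q\mid W,T_{<u}])\,\big\|\,R'_{P_u,i}(P_u)\big)\Big].$$
By the chain rule, the left-hand sides sum to at most $H(W)$. Averaging over $u$ and applying Pinsker's inequality gives
$$\frac1n\sum_{i\in[n]}\mathbb E\big[2\,\mathrm{TV}(R'_{P,i}(Q_W),R'_{P,i}(P))^2\big]\le\frac{H(W)}N.$$
The Cauchy–Schwarz inequality completes the proof. ∎

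To pass from priors to worst-case distributions, we use the following form of the minimax theorem.

**Lemma 11** (Proof in Appendix A). *Let $\Omega$ be finite, and let $g:\Delta_D\times\Omega\times\Delta_D\to[-1,1]$ be $n$-Lipschitz in its first argument with respect to $\mathrm{TV}$. Suppose that for every finitely supported prior on $(Q,\omega)$, some sequential $\varepsilon'$-local protocol with $N$ users achieves $\mathbb E\,g(Q,\omega,P)\le\gamma$. Then for every $\gamma'>\gamma$, a public-coin mixture of these protocols achieves $\mathbb E_P\,g(Q,\omega,P)\le\gamma'$ for all $Q$ and $\omega$.*

*Proof of Theorem 9.* Let $\Omega:=\mathcal F\cup\{1-f:f\in\mathcal F\}$ and
$$g(Q,f,P):=\mathbb E f(\mathcal M(P^n))-\mathbb E f(\mathcal M(Q^n)).$$
Draw $(Q,F)$ from a finitely supported prior on $\Delta_D\times\Omega$, and run Algorithm 1 with the marginal prior on $Q$.

For the analysis, draw fresh samples $X_1,\dots,X_n$ from $Q$ and $X'_1,\dots,X'_n$ from $P$. Set $W:=(F,X_1,\dots,X_n)$, so that $H(W)\le n\ln D+\ln(2|\mathcal F|)$. For $0\le i\le n$, define
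$$Y_i:=\mathcal M(X'_1,\dots,X'_i,X_{i+1},\dots,X_n),\qquad W_i:=(F,X_{i+1},\dots,X_n).$$
Then $\mathbb E\,g(Q,F,P)=\mathbb E F(Y_n)-\mathbb E F(Y_0)$.

Fix $i\in[n]$ and condition on $(W_i,V)$. Given $Q$, the sample $X_i$ is independent of $(W_i,V)$. Hence its conditional law is
$$Q_i:=\mathbb E[Q\mid W_i,V]=\mathbb E[Q_W\mid W_i,V].$$
The samples $X'_j$ remain i.i.d. from $P$ and independent of $X_i$. So the state after step $i$ has law $R_{P,i}(Q_i)$ in the run defining $Y_{i-1}$, and law $R_{P,i}(P)$ in the run defining $Y_i$. The conditioning fixes the remaining inputs and the function $F$. It follows that
$$\begin{aligned}
\mathbb E F(Y_i)-\mathbb E F(Y_{i-1})
&\le\mathbb E\big[\mathrm{TV}(R_{P,i}(Q_i),R_{P,i}(P))\big]\\
&\le2\delta+\mathbb E\big[\mathrm{TV}(R'_{P,i}(Q_i),R'_{P,i}(P))\big]&&\text{(Lemma 7)}\\
&\le2\delta+\mathbb E\big[\mathrm{TV}(R'_{P,i}(Q_W),R'_{P,i}(P))\big]&&\text{(convexity).}
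\end{aligned}$$
Summing over $i$ and using Lemma 10 gives $\mathbb E\,g(Q,F,P)\le2n\delta+\beta/\sqrt2$. Now apply Lemma 11. The resulting bound is two-sided because $\Omega$ contains both $f$ and $1-f$. ∎

*Proof of Theorem 8.* Fix a finitely supported prior and run Algorithm 1. Condition on $(Q,V)$ and replace the samples from $Q$ by samples from $P$, from left to right. As above, this gives
$$\mathrm{TV}(\mathcal M(Q^n),\mathcal M(P^n))\le2n\delta+\sum_{i\in[n]}\mathrm{TV}(R'_{P,i}(Q),R'_{P,i}(P)).\tag{1}$$

Let $W$ consist of $K:=\lceil16\varepsilon^2n^2/\beta^2\rceil$ fresh samples from $Q$, and let $\widehat Q$ be their empirical distribution. Fix $i$ and abbreviate $R':=R'_{P,i}$, which is determined by $V$. By Lemma 7, we can write $\Pr[R'(z)=s]=\mu(s)(1+\phi_s(z))$ with $|\phi_s|\le e^\varepsilon-1\le2\varepsilon$. Given $(Q,V)$, the samples in $W$ are i.i.d. from $Q$, so
$$\mathbb E\big[\mathrm{TV}(R'(Q),R'(\widehat Q))\,\big|\,Q,V\big]=\frac12\sum_s\mu(s)\,\mathbb E\big[|\langle\phi_s,Q-\widehat Q\rangle|\,\big|\,Q,V\big]\le\frac\varepsilon{\sqrt K}.$$
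Since $(W,V)$ determines $R'$ and $\widehat Q$, convexity also gives
$$\mathbb E\big[\mathrm{TV}(R'(Q_W),R'(\widehat Q))\big]\le\mathbb E\big[\mathrm{TV}(R'(Q),R'(\widehat Q))\big]\le\frac\varepsilon{\sqrt K}.$$
By the triangle inequality and Lemma 10, the right-hand side of (1) has expectation at most
$$2n\delta+\frac{2n\varepsilon}{\sqrt K}+n\sqrt{\frac{K\ln D}{2N}}.$$
For $N=\lceil8n^2K\ln D/\beta^2\rceil$, this is at most $2n\delta+3\beta/4$. Apply Lemma 11 with $|\Omega|=1$ and $g=\mathrm{TV}(\mathcal M(Q^n),\mathcal M(P^n))$. ∎

## 4 Separating the Models via Group Products

In this section we show that the number of users in Section 3 is nearly optimal.

**Theorem 12.** *There is a constant $C$ such that the following holds for all $0<\varepsilon\le1$, $n\ge C/\varepsilon$, and $D$ with $\ln D\ge C\ln^2n$. Some task over $[D]$ with at most $D$ distinct answer sets is solved with probability $0.9$ by an $\varepsilon$-pan-private algorithm on $n$ samples, while every fully interactive $\varepsilon$-local protocol that solves it with probability $2/3$ has*
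$$N=\Omega\left(\min\{n^3,\varepsilon^2n^4\}\cdot\frac{\log D}{\log n}\right).$$

Let $G:=\mathrm{SL}_2(\mathbb F_q)$ for an odd prime $q$, so $|G|=q(q^2-1)$. Every nontrivial irreducible representation of $G$ has dimension at least $\kappa:=(q-1)/2$. For $\phi:G\times G\to\mathbb R$ and $c\in G$, define
$$\Gamma_c\phi:=\mathbb E_a[\phi(a,a^{-1}c)]-\mathbb E_{a,b}[\phi(a,b)],$$
where $a,b\in G$ are independent and uniform. We use the mixing inequality for quasirandom groups.

**Fact 13** ([Gow08, BNP08]). *If $\phi(a,b)=f(a)f'(b)$ for some $f,f':G\to[-1,1]$, then $\mathbb E_c[(\Gamma_c\phi)^2]\le1/\kappa$, where $c\in G$ is uniform.*

**The Instances.** The domain is $[k]\times\{0,1\}\times G$. For $\mathbf a,\mathbf b\in G^k$, let $Q_{\mathbf a,\mathbf b}$ be uniform on the $2k$ points $(h,0,a_h)$ and $(h,1,b_h)$, for $h\in[k]$. We consider two kinds of priors:

- $\mathsf{Planted}(c)$: $\mathbf a$ is uniform, and $b_h=a_h^{-1}c$ for all $h$.
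- $\mathsf{Null}$: $\mathbf a$ and $\mathbf b$ are independent and uniform.

**The Pan-Private Algorithm.** Let $L\ge100$, and assume $\varepsilon\le1$ and $\varepsilon n\ge2(880L)^2$. Set
$$B:=\min\left\{n,\left\lfloor\Big(\frac{\varepsilon n}{880L}\Big)^2\right\rfloor\right\},\qquad m:=\left\lfloor\frac{\varepsilon n}{880L\sqrt B}\right\rfloor,\qquad k:=Bm,\qquad\lambda:=\frac{\varepsilon n}{20B}.$$
These choices give
$$\varepsilon n\le B\le n,\qquad m\ge1,\qquad\lambda\le\frac1{20},\qquad\frac{\varepsilon n\sqrt B}{1760L}\le k\le\varepsilon n^{3/2}.\tag{2}$$

Partition $[k]$ into $B$ buckets of size $m$. Since $|G|$ is even, we can fix $\psi:G\to\{\pm1\}$ with mean zero. For $g\in G$, let $\nu_g$ be the distribution on $G$ with mass function $\nu_g(x):=(1+\lambda\psi(gx))/|G|$. Note that if $x\sim\nu_a$, then $b^{-1}x\sim\nu_{ab}$.

> **Algorithm 2** Pan-Private Product Sketch.
>
> **Input:** A stream of $n$ elements of $[k]\times\{0,1\}\times G$.
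> **State:** $(x_j,y_j)_{j\in[B]}$, initially independent uniform elements of $G$.
>
> 1. For each element $(h,\sigma,g)$, let $j$ be the bucket of $h$. Skip the element with probability $1-B/n$. Otherwise, process it as follows:
>    - If $\sigma=0$, draw a fresh $x_j\sim\nu_g$.
>    - If $\sigma=1$, set $y_j\gets g^{-1}x_j$ and then draw a fresh uniform $x_j$.
> 2. Define $\mathrm{score}(g):=\sum_{j\in[B]}\psi(gy_j)$ for $g\in G$.
> 3. **Return** $\mathcal C:=\{g\in G:\mathrm{score}(g)\ge L\sqrt B/2\}$.

**Lemma 14.** *Algorithm 2 is $\varepsilon$-pan-private.*

*Proof.* Fix a stream and the set of skipped positions. By induction on time, the $2B$ registers are independent, and each has a mass function with values in $[(1-\lambda)/|G|,(1+\lambda)/|G|]$. Moreover, the law of $(x_j,y_j)$ depends only on the elements processed in bucket $j$.

Now fix a time, a position $i$ no later than that time, and the skipping decisions at all other positions. Let $\mu$ be the law of the state if position $i$ is skipped. It does not depend on $z_i$. Processing $z_i$ alters the laws of at most two registers. Since $\big(\frac{1+\lambda}{1-\lambda}\big)^2\le1+5\lambda$, this multiplies the probability of each state by a factor in $[1-5\lambda,1+5\lambda]$.

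Position $i$ is processed with probability $B/n$, and $5\lambda B/n=\varepsilon/4$. So for every $z_i$, the law of the state lies pointwise between $(1-\varepsilon/4)\mu$ and $(1+\varepsilon/4)\mu$. The ratio of these bounds is at most $e^\varepsilon$. Averaging over the other skipping decisions proves the lemma. ∎

**Lemma 15.** *Suppose $\kappa\ge n$. Under $\mathsf{Planted}(c)$, with probability at least $0.99$ we have $c\in\mathcal C$ and $|\mathcal C|\le|G|/10$. Under $\mathsf{Null}$, the final values $y_1,\dots,y_B$ are independent and uniform.*

*Proof.* The *pattern* of a run consists of the skipping decisions and the labels $(h,\sigma)$ of the samples. It is independent of $(\mathbf a,\mathbf b)$. Given the pattern and $(\mathbf a,\mathbf b)$, the $y_j$ are independent. Each is either uniform or has law $\nu_{a_hb_{h'}}$, where the pattern determines the case and the indices $h,h'$ in bucket $j$. Call the bucket *matched* if the second case holds with $h=h'$.

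Now average over $(\mathbf a,\mathbf b)$. Distinct buckets involve independent shares, and the average of $\nu_g$ over uniform $g$ is uniform. Under $\mathsf{Null}$, every product $a_hb_{h'}$ is uniform, which proves the last claim. Under $\mathsf{Planted}(c)$, the product is $c$ if $h=h'$ and uniform otherwise. So, given the pattern, the $y_j$ are independent, with law $\nu_c$ in matched buckets and uniform law elsewhere.

Next we count matched buckets. Let $E_j$ be the event that bucket $j$ processes exactly two elements, labeled $(h,0)$ and then $(h,1)$ for some $h$. This event implies that $j$ is matched. Each position is processed in bucket $j$ with probability $1/n$, so
$$\Pr[E_j]=\binom n2\frac{(1-1/n)^{n-2}}{n^2}\cdot\frac1{4m}=\frac{(1-1/n)^{n-1}}{8m}\ge\frac1{22m}.$$
For $j\ne j'$, the bound $1-2/n\le(1-1/n)^2$ and the AM–GM inequality give
$$\frac{\Pr[E_j\cap E_{j'}]}{\Pr[E_j]\Pr[E_{j'}]}=\frac{\binom{n-2}2(1-2/n)^{n-4}}{\binom n2(1-1/n)^{2n-4}}\le\frac{n^3(n-2)(n-3)}{(n-1)^5}\le1.$$
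Hence the number of events $E_j$ that occur has variance at most its mean. By Chebyshev's inequality, the number $Z$ of matched buckets is at least $B/(44m)$, except with probability $88m/B\le1/(10L\sqrt B)\le0.001$.

For any pattern with $Z\ge B/(44m)$, $\mathrm{score}(c)$ is a sum of $B$ independent signs with total mean $\lambda Z\ge\varepsilon n/(880m)\ge L\sqrt B$. By Hoeffding's inequality, $c\notin\mathcal C$ with probability at most $e^{-L^2/8}$.

It remains to bound $|\mathcal C|$. Let $r(g):=\mathbb E_y[\psi(gy)\psi(cy)]$ for uniform $y$. Substituting $a=gy$ shows that $r(g)=\Gamma_g\phi$ for $\phi(a,b)=\psi(a)\psi(cb^{-1})$. By Fact 13, $\mathbb E_g[r(g)^2]\le1/\kappa\le1/B$. Given any pattern, $\mathrm{score}(g)$ has mean $\lambda Zr(g)$ and variance at most $B$. Thus $\mathbb E[\mathrm{score}(g)^2]\le2B$ for uniform $g$, and so $\mathbb E|\mathcal C|\le8|G|/L^2$. By Markov's inequality, $|\mathcal C|>|G|/10$ with probability at most $0.008$. The three failure probabilities sum to less than $0.01$. ∎

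**The Local Lower Bound.** Fix a local protocol. Let $\mathcal T_c$ and $\mathcal T_{\mathrm{null}}$ be the laws of its transcript under $\mathsf{Planted}(c)$ and $\mathsf{Null}$.

**Lemma 16.** *Let $\varepsilon\le1$, $k\ge8$, and $\eta:=2\varepsilon/k$. Let $d$ be a positive integer with $\kappa\ge\eta^{-8d}$. Every fully interactive $\varepsilon$-local protocol with $N\le d/(24\eta^2)$ users satisfies*
$$\mathbb E_c\big[\mathrm{TV}(\mathcal T_c,\mathcal T_{\mathrm{null}})\big]\le4k\,e^{-d/3}.$$

*Proof.* By Fact 6, on i.i.d. inputs from $Q$ the transcript $t$ has probability
$$\Psi_Q(t):=\rho(t)\prod_{u\in[N]}\langle\ell_u(t,\cdot),Q\rangle.$$
Expanding the product shows that $\sum_t\Psi_Q(t)=1$ for every *signed* measure $Q$ of total mass one.

*Step 1: The dependence on one pair.* Fix $h\in[k]$ and all pairs of shares other than the $h$th. Let $Q^{a,b}$ be the instance whose $h$th pair is $(a,b)$, and let $Q^0:=Q^{\mathrm{id},\mathrm{id}}$. For a transcript $t$, define
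$$\alpha_u(a):=\frac{\ell_u(t,(h,0,a))-\ell_u(t,(h,0,\mathrm{id}))}{2\varepsilon},\qquad\alpha'_u(b):=\frac{\ell_u(t,(h,1,b))-\ell_u(t,(h,1,\mathrm{id}))}{2\varepsilon}.$$
These functions take values in $[-1,1]$. They depend on $t$ and $h$, but not on the other pairs. We have
$$\Psi_{Q^{a,b}}(t)=\Psi_{Q^0}(t)\prod_{u}(1+\xi_u),\qquad\xi_u:=w_u\big(\alpha_u(a)+\alpha'_u(b)\big),$$
where $w_u:=\varepsilon/\big(k\langle\ell_u(t,\cdot),Q^0\rangle\big)\in(0,\eta/2]$. In particular, $|\xi_u|\le\eta\le1/4$. Write $\prod_u(1+\zeta\xi_u)=\sum_r\zeta^rs_r$, where $s_r=s_r(t,a,b)$ is the $r$th elementary symmetric polynomial in the $\xi_u$.

*Step 2: High degrees.* Fix $a,b$, and let $\mathbb E^0$ denote expectation over $t\sim\Psi_{Q^0}$. For real $x$, the signed measure $Q^0+x(Q^{a,b}-Q^0)$ has total mass one. Hence $\mathbb E^0\prod_u(1+x\xi_u)=1$.

Let $\zeta=x+\mathrm iy$ with $|\zeta|=2$. Then $1+x\xi_u\ge1/2$, so
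$$|1+\zeta\xi_u|=(1+x\xi_u)\sqrt{1+\frac{y^2\xi_u^2}{(1+x\xi_u)^2}}\le(1+x\xi_u)\,e^{8\eta^2}.$$
Therefore $\mathbb E^0\big|\prod_u(1+\zeta\xi_u)\big|\le e^{8N\eta^2}\le e^{d/3}$. Cauchy's coefficient formula on this circle gives $\mathbb E^0|s_r|\le2^{-r}e^{d/3}$, and thus
$$\sum_{r>d}\mathbb E^0|s_r|\le2^{-d}e^{d/3}\le e^{-d/3}.\tag{3}$$

*Step 3: Low degrees.* For disjoint $I,J\subseteq[N]$, let $\phi_{I,J}(a,b):=\prod_{u\in I}\alpha_u(a)\prod_{u\in J}\alpha'_u(b)$. Define
$$\Phi_h(t,c):=\sum_{\substack{I\cap J=\emptyset\\|I|+|J|\le d}}(\eta/2)^{|I|+|J|}\,|\Gamma_c\phi_{I,J}|.$$
This quantity does not depend on the other pairs. The weights $w_u$ do not depend on $(a,b)$, so expanding $s_r$ shows that, for every choice of the other pairs,
$$\Big|\Gamma_c\sum_{r\le d}s_r(t,\cdot,\cdot)\Big|\le\Phi_h(t,c).\tag{4}$$
For each fixed $t$, Fact 13 gives
$$\mathbb E_c\,\Phi_h(t,c)\le\kappa^{-1/2}\sum_{r\le d}\binom Nr\eta^r\le\kappa^{-1/2}\eta^{-d}\sum_{r\ge0}\frac{(N\eta^2)^r}{r!}\le\eta^{3d}e^{d/24}\le\eta^{2d}.$$
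Call $t$ *good for $c$* if $\Phi_h(t,c)\le\eta^d$ for all $h\in[k]$. By Markov's inequality and a union bound, each $t$ is good for all but a $k\eta^d$ fraction of the elements $c$. Since $\mathcal T_{\mathrm{null}}$ does not depend on $c$,
$$\mathbb E_c\Pr_{t\sim\mathcal T_{\mathrm{null}}}[t\text{ is not good for }c]\le k\eta^d.\tag{5}$$

*Step 4: Hybrids.* Fix $c$. Let $\mathcal T^{(h)}$ be the law of the transcript when the first $h$ pairs are drawn as in $\mathsf{Planted}(c)$ and the rest as in $\mathsf{Null}$. Then
$$\mathcal T^{(h)}(t)-\mathcal T^{(h-1)}(t)=\mathbb E\Big[\Psi_{Q^0}(t)\cdot\Gamma_c\sum_rs_r(t,\cdot,\cdot)\Big],$$
where the expectation is over the pairs other than the $h$th. We bound the degrees $r\le d$ by (4). For the degrees $r>d$, we apply (3) to each of the two averages that define $\Gamma_c$. This gives
$$\sum_{t\text{ good for }c}\big|\mathcal T^{(h)}(t)-\mathcal T^{(h-1)}(t)\big|\le\eta^d+2e^{-d/3}.$$
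Since $\mathcal T^{(0)}=\mathcal T_{\mathrm{null}}$ and $\mathcal T^{(k)}=\mathcal T_c$, we obtain
$$\mathrm{TV}(\mathcal T_c,\mathcal T_{\mathrm{null}})=\sum_t\big(\mathcal T_{\mathrm{null}}(t)-\mathcal T_c(t)\big)_+\le\Pr_{t\sim\mathcal T_{\mathrm{null}}}[t\text{ is not good for }c]+k\big(\eta^d+2e^{-d/3}\big).$$
Average over $c$, and use (5) together with $\eta^d\le e^{-d/3}$. ∎

**Putting things together.**

*Proof of Theorem 12.* Take $L=100$. By Bertrand's postulate, choose a prime $q\in[D^{1/6}/2,D^{1/6}]$. Let $d:=\lfloor\ln D/(84\ln n)\rfloor$. If $C$ is large enough, then the assumptions behind (2) hold, $k\ge8$, and
$$2k|G|\le2n^{3/2}\sqrt D\le D,\qquad\kappa\ge D^{1/7}\ge n^{12d}\ge\max\{n,\eta^{-8d}\},\qquad4ke^{-d/3}\le0.01.$$
So the domain embeds in $[D]$, and Lemmas 15 and 16 apply. Algorithm 2 skips any element outside the embedded domain, which does not affect Lemma 14.

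For a planted instance with common product $c$, let the correct answers be the subsets of $G$ that contain $c$ and have size at most $|G|/10$. There are at most $|G|\le D$ answer sets. Let $\mathcal Q$ consist of the planted instances on which Algorithm 2 is correct with probability at least $0.9$. By Lemma 15 and Markov's inequality, $\mathcal Q$ has probability at least $0.9$ under each $\mathsf{Planted}(c)$.

A local protocol that solves this task with probability $2/3$ is therefore correct with probability at least $0.6$ under $\mathsf{Planted}(c)$ with uniform $c$. On the other hand, an answer computed from a transcript drawn from $\mathcal T_{\mathrm{null}}$ is correct for an independent uniform $c$ with probability at most $0.1$. If $N\le d/(24\eta^2)$, Lemma 16 bounds the success probability by $0.11$, a contradiction. Hence, by (2),
$$N>\frac{dk^2}{96\varepsilon^2}=\Omega\left(\frac{d\,n^2B}{L^2}\right).\tag{6}$$
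The theorem follows because $B=\Omega(\min\{n,\varepsilon^2n^2\})$ and $d=\Omega(\log D/\log n)$. ∎

## 5 Testing, Estimation, and Learning

We now apply the simulations to statistical problems. In each case, the local protocol computes $P$ and then outputs a sample from $\mathcal M(P^n)$. The second step uses no private data.

**Corollary 17.** *Let $\mathcal M$ be $(\varepsilon,\delta)$-pan-private on $n$ samples, let $\beta\in(0,1)$, and let $\beta':=\beta+2n\delta$. Each of the following is achieved by a sequential $\varepsilon'$-local protocol with $O(n^3\log D/\beta^2)$ users. If $1/n\le\varepsilon\le1$, each is also achieved with $O(\varepsilon^2n^4\log D/\beta^4)$ users.*

1. *(Testing and search.) If $\mathcal M$ solves a task with at most $D^n$ distinct answer sets with probability $p$, then the protocol solves it with probability $p-\beta'$.*
2. *(Risk minimization.) Given a function $\mathrm{loss}(y,z)\in[0,1]$, for every $Q$ the expected population loss of the protocol is within $\beta'$ of that of $\mathcal M$.*
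3. *(Estimation.) Let $\theta$ map $\mathcal Q$ into any metric space. If, for every $Q\in\mathcal Q$, $\mathcal M$ estimates $\theta(Q)$ to within $\alpha$ with probability at least $1-\gamma$, then the protocol estimates it to within $3\alpha$ with probability at least $1-3\gamma-\beta'$.*

*Proof.* The second bound on the number of users is immediate from Theorem 8. For the first, we apply Theorem 9. In part 1, let $\mathcal F$ consist of the indicators of the answer sets. In part 2, let $\mathcal F=\{\mathrm{loss}(\cdot,z):z\in[D]\}$ and average the guarantee over $z\sim Q$.

In part 3, use the functions $f_S(y):=\Pr[\mathrm{dist}(y,\mathcal M(S))\le2\alpha]$ for $S\in[D]^n$. Two independent runs of $\mathcal M$ on $Q^n$ are within $2\alpha$ of each other with probability at least $1-2\gamma$. Averaging the guarantee over $S\sim Q^n$, the protocol's output is within $2\alpha$ of an independent run with probability at least $1-2\gamma-\beta'$. That run is within $\alpha$ of $\theta(Q)$ except with probability $\gamma$. ∎

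Part 3 covers the symmetric properties studied in [GKKM22]. Read in the contrapositive, it turns any local lower bound of $N$ users for an estimation problem into a pan-private lower bound of $\Omega((N/\log D)^{1/3})$ samples, with constant-factor changes in accuracy and failure probability.

An SQ algorithm with tolerance $\tau$ adaptively submits functions $\phi:[D]\to[-1,1]$ and receives arbitrary values within $\tau$ of $\mathbb E_Q\phi$. We recall its relation to local DP.

**Fact 18** ([KLNRS11]). *Fix constants $\varepsilon,\beta>0$. A sequential $\varepsilon$-local protocol with $N$ users can be simulated to within total variation $\beta$ by an SQ algorithm that makes $O(N)$ queries in expectation, with tolerance $\Omega(1/N)$. Conversely, a sequential $\varepsilon$-local protocol with $O(t\log(2t)/\tau^2)$ users can answer $t$ adaptive queries with tolerance $\tau$, except with probability $\beta$.*

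**Corollary 19.** *Consider any task over $[D]$.*

1. *If a $(1,\frac1{100n})$-pan-private algorithm solves it with probability $0.9$ from $n$ samples, then an SQ algorithm solves it with probability $0.8$ using $O(n^4\log D)$ queries of tolerance $\Omega(1/(n^4\log D))$.*
2. *If an SQ algorithm solves it with probability $0.9$ using $t$ queries of tolerance $\tau$, then a strongly $1$-pan-private algorithm solves it with probability $0.8$ from $O(t\log(2t)/\tau^2)$ samples.*

*Proof.* For part 1, apply Theorem 8 and then Fact 18, each with $\beta=0.02$. Abort if the number of queries exceeds 50 times the bound on its expectation. The success probability drops by at most $0.08$ in total.

For part 2, apply Fact 18 with $\beta=0.1$ and, as in [AJM20], store the transcript of the local protocol as the state. Every state and the output are post-processings of the final transcript. ∎

In particular, a concept class over $\{0,1\}^d$ is pan-privately learnable from polynomially many samples exactly when it has polynomial SQ complexity. This holds for realizable and agnostic learning, with or without assumptions on the distribution.

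## 6 Conclusions and Future Directions

We have shown that on i.i.d. data, pan-privacy saves only polynomially many samples over local privacy. For testing, estimation, and risk minimization the saving is at most cubic, up to a factor of $\log D$, and the exponent 3 is attained. Several questions remain open.

Theorem 12 and Corollary 17 differ by a factor of $\log n$. The loss comes from Step 3 of Lemma 16, which ignores cancellation between monomials.

For tasks with arbitrarily many answer sets, Theorem 8 is optimal up to the same factor when $\varepsilon\le n^{-1/2}$. For constant $\varepsilon$, our results only place the exponent for such tasks between 3 and 4.

For strong pan-privacy, Appendix B shows that the exponent 3 is optimal. We do not know whether the product $n^3\log D$ is necessary there when $D$ is very large.

Finally, our protocol computes posterior means and relies on a minimax argument. It would be interesting to know whether efficient pan-private algorithms have efficient local simulations.

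## A Missing Proofs from Sections 2 and 3

### A.1 Proof of Lemma 7

Fix $z$, and let $r$ be the mass function of $R(z)$. Privacy gives
$$\sum_s\big(r(s)-e^\varepsilon\mu(s)\big)_+\le\delta\qquad\text{and}\qquad\sum_s\big(e^{-\varepsilon}\mu(s)-r(s)\big)_+\le\delta.$$
Let $\tilde r(s)$ be $r(s)$ clipped to the interval $[e^{-\varepsilon}\mu(s),e^\varepsilon\mu(s)]$.

If $\tilde r$ has total mass at most one, let $r'$ be a point of total mass one on the segment from $\tilde r$ to $e^\varepsilon\mu$. Then $r'\ge\min\{r,e^\varepsilon\mu\}$, so $\mathrm{TV}(r,r')=\sum_s(r(s)-r'(s))_+\le\delta$.

Otherwise, take $r'$ of total mass one on the segment from $\tilde r$ to $e^{-\varepsilon}\mu$. Then $r'\le\max\{r,e^{-\varepsilon}\mu\}$, so $\mathrm{TV}(r,r')=\sum_s(r'(s)-r(s))_+\le\delta$.

In both cases $e^{-\varepsilon}\mu\le r'\le e^\varepsilon\mu$, and we let $R'(z)$ have law $r'$. ∎

### A.2 Proof of Lemma 11

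Let $\tau>0$, and let $\mathcal N$ be a finite $\tau$-net of $\Delta_D$ in total variation. Associate with each protocol the vector of values $\mathbb E_P\,g(Q,\omega,P)$, indexed by $(Q,\omega)\in\mathcal N\times\Omega$. The vectors of finite public-coin mixtures of the given protocols form a convex set $\mathcal K$.

Suppose $\mathcal K$ misses the open convex set of vectors whose coordinates are all below $\gamma+\tau$. A separating hyperplane must have a nonnegative normal vector. After normalization, this vector is a prior under which every protocol in $\mathcal K$ has value at least $\gamma+\tau$. This contradicts the hypothesis.

So some mixture has value below $\gamma+\tau$ on all of $\mathcal N\times\Omega$. Moving $Q$ by $\tau$ changes the law of $P$ by at most $N\tau$ in total variation, and changes $g$ by at most $n\tau$. The mixture therefore has value at most $\gamma+(1+2N+n)\tau$ everywhere. Taking $\tau$ small completes the proof. ∎

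## B On Strong Pan-Privacy

Lemma 14 protects each state of Algorithm 2, but not a state together with the output. Here we show that the exponent 3 remains necessary under the stronger definition, even when the output is a single bit.

**Theorem 20.** *Fix $\varepsilon\in(0,1]$. For all sufficiently large $n$, there is a binary testing problem with $\log D=O(\log^2n)$ that a strongly $\varepsilon$-pan-private algorithm solves with probability $0.9$ from $n$ samples, while every fully interactive $\varepsilon$-local protocol that solves it with probability $2/3$ needs $\Omega(n^3/\log n)$ users.*

*Proof.* Let $D:=\lceil\exp(C\ln^2n)\rceil$, and choose $q$ and $d$ as in the proof of Theorem 12. Set $L:=\sqrt{32\ln(1000|G|)}$. Both $d$ and $L$ are $\Theta(\log n)$. For large $n$, the hypotheses of Lemmas 14–16 hold, $4ke^{-d/3}\le0.01$, and $B=n$.

Run Algorithm 2 with its last step replaced by the following. Draw discrete Laplace noise $\Lambda$, with $\Pr[\Lambda=j]\propto e^{-\varepsilon|j|/4}$ for $j\in\mathbb Z$. Accept if and only if
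$$\max_{g\in G}\mathrm{score}(g)+\Lambda\ge\tfrac38L\sqrt n.$$

*Privacy.* Consider two streams that differ at position $i$, and an intrusion at time $t$. If $i\le t$, the pair ($s_t$, output) is the same post-processing of $s_t$ for both streams, so Lemma 14 applies.

If $i>t$, the state $s_t$ has the same law for both streams. Condition on $s_t$ and on a separate random string for each later step, shared between the two runs. The final states then differ only in the buckets of the two versions of the $i$th element. Hence the maximum scores differ by at most 4, and adding $\Lambda$ makes the output $\varepsilon$-DP.

*Accuracy.* Under $\mathsf{Planted}(c)$, Lemma 15 shows that the maximum score is at least $L\sqrt n/2$ with probability at least $0.99$. Under $\mathsf{Null}$, the $y_j$ are independent and uniform. By Hoeffding's inequality and a union bound, the maximum score then exceeds $L\sqrt n/4$ with probability at most $|G|e^{-L^2/32}=0.001$. For large $n$, we also have $\Pr[|\Lambda|\ge L\sqrt n/8]\le0.001$. So the test errs with probability at most $0.011$ under either prior.

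*The testing problem.* Let $\mathcal Q_1$ consist of the planted instances that the test accepts with probability at least $0.9$. Let $\mathcal Q_0$ consist of the instances $Q_{\mathbf a,\mathbf b}$ that it rejects with probability at least $0.9$. These families are disjoint, and the task is to decide which one contains $Q$. By Markov's inequality, $\mathcal Q_1$ has probability at least $0.89$ under each $\mathsf{Planted}(c)$, and $\mathcal Q_0$ has probability at least $0.89$ under $\mathsf{Null}$.

A local protocol that solves the task with probability $2/3$ thus accepts with probability at least $0.59$ under each $\mathsf{Planted}(c)$, and at most $0.41$ under $\mathsf{Null}$. By Lemma 16, it must satisfy (6). This gives $N=\Omega(dn^3/L^2)=\Omega(n^3/\log n)$. ∎
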